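\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\HH{\mathcal H}\def\KK{\mathcal K}\def\RR{\mathcal R}
\def\eps{\varepsilon}\def\ov{\overline}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Cascades for NLS with third order dispersion]{Exponential growth of Sobolev norms for the cubic Schr\"odinger equation with third order dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic Schr\"odinger equation with third order dispersion on the circle. In the resonant case we construct, for any $s>0$, arbitrarily small solutions whose whole mass goes to infinite frequency and whose $H^s$ norm grows exponentially. We also construct smooth solutions which exceed any given subexponential rate. Upper bounds show that the first result is sharp up to a factor $\sqrt3/2$ in the exponent, and that the second is sharp.
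\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{General introduction}

Near the zero-dispersion wavelength of an optical fibre, the second order dispersion is small and the next term of the dispersion relation has to be kept \cite{Ag}. With periodic boundary conditions, one obtains the equation
\begin{equation}\label{eq}
\left\{
\begin{aligned}
&i\partial_tu-i\partial_x^3u-\beta\partial_x^2u=|u|^2u,\quad (t,x)\in\R\times\T,\\
&u(0,\cdot)=u_0,
\end{aligned}
\right.
\end{equation}
where $\T=\R/2\pi\Z$ and $\beta\in\R$. The zero-dispersion point is $\beta=0$. Equation \eqref{eq} is globally well-posed in $H^s(\T)$ for all $s\ge0$, see \cite{MT1} and \cite[Section 1]{OTT}.

The dispersion relation is $\omega(n)=n^3-\beta n^2$, and for $n=n_1-n_2+n_3$ we have
\begin{equation}\label{phase}
\omega(n)-\omega(n_1)+\omega(n_2)-\omega(n_3)=3(n-n_1)(n-n_3)\Big(n_1+n_3-\frac{2\beta}3\Big).
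\end{equation}
As in \cite{OTT}, we call $\beta$ \emph{resonant} if $2\beta/3\in\Z$, so that the last factor can vanish.

\subsection{Mathematical motivation}

Bourgain \cite{B00} asked whether a periodic solution of the nonlinear Schr\"odinger equation can have unbounded Sobolev norms, and how fast these norms can grow. For the usual cubic equation on the circle, integrability keeps them bounded. Equation \eqref{eq} differs from it by one linear term with constant coefficients, and to our knowledge no unbounded orbit of \eqref{eq} was known, for any $\beta$. The results of \cite{MT2,OTT} on low regularity solutions and on Gaussian measures (see also \cite{DT}) rely on a smoothing effect which is not available for resonant $\beta$.

In this paper we answer both questions for every resonant $\beta$, and we show that the size of the growth depends on the arithmetic of $\beta$.

\subsection{Symmetries and conservation laws}

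Write $u=\sum u_ne^{inx}$. Phase rotations, space translations and time translations give the conservation of
$$M(u)=\sum|u_n|^2,\qquad \sum n|u_n|^2,\qquad \sum\omega(n)|u_n|^2+\frac1{4\pi}\int_\T|u|^4dx.$$
The equation is also invariant under $u\mapsto\ov u(-t,-x)$. The energy has no sign. For instance, when $\beta=0$, a pair of modes $\pm n$ with equal amplitudes carries neither momentum nor kinetic energy, however large $n$ is. Our solutions pass through an infinite sequence of such pairs.

\subsection{Bounds on Sobolev norms}

We begin with upper bounds which hold for all solutions.

\begin{thm}\label{upper}
Let $s>0$, $u_0\in H^s(\T)\setminus\{0\}$ and $M=M(u_0)$. There exists $C=C(\beta,s,M)$ such that for all $t\in\R$
$$
\begin{aligned}
&\|u(t)\|_{H^s}\le C\langle t\rangle^{7s}\|u_0\|_{H^s}&&\text{if }\ 2\beta/3\notin\Z,\\
&\|u(t)\|_{H^s}\le C\langle t\rangle^{7s}e^{M|t|}\|u_0\|_{H^s}&&\text{if }\ 2\beta/3\in\Z.
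\end{aligned}
$$
If moreover $u_0\in\mathcal C^\infty(\T)$, then $\log\|u(t)\|_{H^s}=o(|t|)$ as $|t|\to\infty$.
\end{thm}

The proof is a variant of the usual iteration of local estimates \cite{B96,Soh}, and we have not tried to optimize the power of $t$. The useful feature is that the exponential rate does not depend on $s$.

\subsection{Cascades and growth of Sobolev norms}

Our main result shows that exponential growth does occur in the resonant case.

\begin{thm}\label{main}
Assume that $2\beta/3\in\Z$. Let $s>0$ and $0<\kappa<\sqrt3/2$. For every $M>0$ there exist $c>0$ and $u_0\in H^s(\T)$ with $M(u_0)=M$ such that the solution of \eqref{eq} satisfies
$$\|u(t)\|_{H^s}\ge c\,e^{\kappa Mt}\quad\text{for all }t\ge0,$$
and $u(t)\rightharpoonup0$ weakly in $L^2(\T)$ as $t\to+\infty$. For $M\le1$ we have $\|u_0\|_{H^s}\le C\sqrt M$, with $C$ independent of $M$.
\end{thm}

Since the mass is conserved, the weak convergence means that all of it leaves every bounded set of frequencies. For smooth data, the only limitation on the growth is the one given by Theorem~\ref{upper}:

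\begin{thm}\label{smooth}
Assume that $2\beta/3\in\Z$. Let $g:\R_+\to[1,+\infty)$ be continuous, with $\log g(t)=o(t)$. For every $M>0$ there exists $u_0\in\mathcal C^\infty(\T)$ with $M(u_0)=M$ such that, as $t\to+\infty$,
$$u(t)\rightharpoonup0\ \text{ in }L^2(\T)\qquad\text{and}\qquad \frac{\|u(t)\|_{H^s}}{g(t)}\longrightarrow+\infty\quad\text{for all }s>0.$$
For $M\le1$ we have $\|u_0\|_{H^s}\le C_s\sqrt M$ for all $s$, with $C_s$ independent of $M$.
\end{thm}

Reversing time gives a consequence for the Cauchy problem. Let us call renormalized equation the one obtained from \eqref{eq} by replacing $|u|^2u$ with $(|u|^2-2M(u))u$. For non-resonant $\beta$, it is locally well-posed in $H^s$ when $s>-1/6$ \cite{MT2}. Its well-posedness in negative Sobolev spaces for resonant $\beta$ is stated as an open problem at the end of \cite[Section 1]{OTT}.

\begin{cor}\label{infl}
Assume that $2\beta/3\in\Z$ and let $-3/2<s<0$. There exist smooth solutions $u^{(k)}$ of the renormalized equation and times $t_k\to0$ such that $\|u^{(k)}(0)\|_{H^s}\to0$ and $\|u^{(k)}(t_k)\|_{H^s}\to+\infty$. In particular, this equation is ill-posed in $H^s(\T)$.
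\end{cor}

Let us compare with earlier results. For the cubic NLS on $\T^2$, arbitrarily large finite growth was obtained in \cite{CKSTT,GK}. Unbounded orbits were then found for its resonant truncation \cite{Hani} and on wave guides \cite{HPTV}, and recently for the equation itself \cite{Chen2}. There the growth is at most polynomial, see for instance \cite{PTV}. On the circle, unbounded orbits are known for the Szeg\H{o} equation \cite{GG} and for the half-wave equation \cite{Chen1}, and exponential growth occurs for integrable variants of the Szeg\H{o} equation \cite{Xu,Thi}. These equations are nonlocal. Finite transfers of energy in dimension one are constructed in \cite{GPT,Giu,MM}. We are not aware of an earlier example of exponential growth for a scalar Schr\"odinger equation on the circle with a constant coefficient differential operator and the nonlinearity $|u|^2u$.

The proof starts from the fact that the resonant part of \eqref{eq}, restricted to balanced pairs of modes, is the toy model of \cite{CKSTT} with all the sites coupled to each other. The ``slider'' orbits of \cite{CKSTT} therefore connect any two pairs. We glue infinitely many of them, in the spirit of \cite{TS,Lin}. The main difficulty is that every pair is unstable at all times. The non-resonant terms may leave a small difference between the amplitudes of the two modes of a pair, and this would prevent the pair from being emptied and make it grow again. We cancel all these differences exactly by maximizing an action over the positions of the pairs and the transition times. This use of a reduced action comes from the variational approach to Arnold diffusion \cite{Bessi,BB}.

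We do not know the best constant in Theorem~\ref{main}, which lies in $[\sqrt3/2,1]$, nor whether unbounded orbits exist for non-resonant $\beta$.

\subsection{Plan of the paper}

Theorem~\ref{upper} is proved in Section~\ref{S2}. In Section~\ref{S3} we construct solutions which visit a prescribed sequence of frequencies, and we deduce the other results. A normal form and a linear estimate are proved in the appendix.

\subsection{On related equations}

Complex conjugation changes $\beta$ into $-\beta$ and reverses the sign of the nonlinearity. Hence all our results hold for both signs.

\subsection{Notations}

We set $\langle t\rangle=(1+t^2)^{1/2}$ and $\|u\|_{H^s}^2=\sum\langle n\rangle^{2s}|u_n|^2$. For a sequence $a$ indexed by odd integers, we write
$$\|a\|=\sum|a_n|,\qquad \|a\|_W=\sum W(n)|a_n|,\qquad \nu(a)=\sum\frac{|a_n|}{|n|}.$$
The vector field of a real Hamiltonian $F$ is $X_F=-i\,\partial F/\partial\ov a$.

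\section{Bounds on Sobolev norms: proof of Theorem~\ref{upper}}\label{S2}

Let $\|f\|_{X^{0,b}}=\|\langle\tau+\omega(n)\rangle^b\widehat f(\tau,n)\|_{L^2_\tau\ell^2_n}$. We use the Strichartz estimate (\cite{B93} for $\beta=0$, and \cite[Proposition 2.4]{MT1})
\begin{equation}\label{str}
\|f\|_{L^4(\R\times\T)}\le C\|f\|_{X^{0,b}},\qquad b>1/3.
\end{equation}
Fix $b$ with $\frac13+\frac17<b<\frac12$. By continuity of the flow and reversibility, we may assume that $u_0$ is smooth and $t\ge0$. For $K\ge1$ set
$$W(n)=\max\Big(1,\frac{|n-\beta/3|}K\Big)^s,\qquad E(t)=\sum W(n)^2|u_n(t)|^2.$$
We have $W(n_1-n_2+n_3)\le3^s\max_iW(n_i)$. Together with \eqref{str} and the conservation of mass, the usual contraction argument gives $\ell>0$ and $C$, depending on $(\beta,s,M)$ but not on $K$, such that for all $I=[t',t'']$ with $|I|\le\ell$
\begin{equation}\label{loc}
\|\mathbf 1_Iu\|_{X^{0,b}}\le C,\qquad \|\mathbf 1_IWu\|^2_{X^{0,b}}\le CE(t').
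\end{equation}
Here $W$ acts as a Fourier multiplier, and we used that $\mathbf 1_I$ is bounded on $X^{0,b}$ for $b<1/2$. Next,
$$\dot E=2\Im\sum_{n=n_1-n_2+n_3}\big(W(n)^2-1\big)u_{n_1}\ov{u_{n_2}}u_{n_3}\ov{u_n}.$$

$\bullet$ The terms with $n_1=n$ or $n_3=n$ are real and do not contribute.

$\bullet$ If $k=2\beta/3\in\Z$, the terms with $n_1+n_3=k$ give
$$2\Im\Big(\sum_{n_1}u_{n_1}u_{k-n_1}\sum_n\big(W(n)^2-1\big)\ov{u_n}\,\ov{u_{k-n}}\Big).$$
This is at most $2ME$, because $W(k-n)=W(n)$.

$\bullet$ In the remaining terms, the three factors of \eqref{phase} are at least $c_\beta>0$ in modulus, and their sum $2(n-\beta/3)$ is at least $2K$ in modulus. Hence one of the four modulations is at least $cK$. We apply Plancherel, H\"older and \eqref{str} with the exponent $b-1/7$. By \eqref{loc}, the integral of these terms over $I$ is at most $CK^{-1/7}E(t')$.

Set $M'=M$ in the resonant case and $M'=0$ otherwise. By Gronwall's lemma, $E(t'')\le(1+CK^{-1/7})e^{2M'|I|}E(t')$, and by iteration
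$$E(t)\le\exp\big(2M't+CK^{-1/7}\langle t\rangle\big)E(0).$$
Since $\|u\|_{H^s}^2\le CK^{2s}E$ and $E(0)\le C\|u_0\|_{H^s}^2$, the choice $K=\langle t\rangle^7$ gives the two bounds.

For smooth data, we interpolate between $L^2$ and $H^{s'}$. This gives $\limsup t^{-1}\log\|u(t)\|_{H^s}\le Ms/s'$ for all $s'>s$, hence the last claim. \qed

\section{Construction of the cascades}\label{S3}

\subsection{Solutions with a prescribed itinerary}

Assume that $2\beta/3\in\Z$, and let $d\ge1$ be such that $\beta/3+d\in\Z$. Then $\beta/3+dn\in\Z$ for all odd $n$. We look for a solution of the form
\begin{equation}\label{ansatz}
u(t,x)=\sqrt M\,e^{-\frac32iMt}\sum_{n\text{ odd}}a_n\Big(\frac{\sqrt3}2Mt\Big)e^{i(\beta/3+dn)x-i\omega(\beta/3+dn)t}.
\end{equation}
By \eqref{phase}, equation \eqref{eq} becomes
\begin{equation}\label{sys}
i\dot a_n=\frac2{\sqrt3}\Big(\sum_{n_1-n_2+n_3=n}e^{i\Phi t/\eps}a_{n_1}\ov{a_{n_2}}a_{n_3}-\frac32a_n\Big),\qquad \eps=\frac{\sqrt3M}{2d^3},
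\end{equation}
where all indices are odd and $\Phi=3(n-n_1)(n-n_3)(n_1+n_3)$. Each of $2n,2n_1,2n_2,2n_3$ is a signed sum of the three factors of $\Phi$, which are even integers. Therefore
\begin{equation}\label{gain}
\Phi\ne0\quad\Longrightarrow\quad|\Phi|\ge\max(|n|,|n_1|,|n_2|,|n_3|).
\end{equation}

\begin{thm}\label{itin}
Let $0<\lambda<1$, and let $T$ be large enough depending on $\lambda$. Let $(N_j)_{j\ge0}$ be distinct positive odd integers such that $\sum1/N_j<\infty$ and $\log N_j=O(j)$. There exists $\eps_0>0$ such that, for $0<\eps\le\eps_0$, system \eqref{sys} has a solution $a\in\mathcal C(\R_+,\ell^1)$ with $\sum|a_n|^2=1$, and there are times $0=t_1<t_2<\cdots$ with $T\le t_{j+1}-t_j\le T+1$, such that
\begin{enumerate}[$(i)$]
\item $|a_{N_j}(t)|^2+|a_{-N_j}(t)|^2\ge1/3$ for $t\in[t_j,t_{j+1}]$;
\item $\nu(a(t))\le C\sum_{j\ge1}e^{-|t-t_j|/2}N_j^{-1}$ for $t\ge0$;
\item $\sum|n|^s|a_n(0)|\le C_s$ for every $s>0$ such that $N_j^s=O(e^{\lambda jT})$.
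\end{enumerate}
The constants $C$ and $C_s$ do not depend on $\eps$.
\end{thm}

The function \eqref{ansatz} is then bounded on $[0,t]\times\T$. It thus belongs locally to $X^{0,1}$, and it is the solution given by the well-posedness theory.

\subsection{Proof of Theorems~\ref{main} and~\ref{smooth} and of Corollary~\ref{infl}}

Given $M$, we choose $d$ so large that $\eps\le\eps_0$. The same $d$ can be used for all $M\le1$, so that $(iii)$ gives the bounds on $u_0$. By $(ii)$ we have $\nu(a(t))\to0$, hence $u(t)\rightharpoonup0$. Finally $t_{j+1}\le j(T+1)$, and $(i)$ shows that, for a nondecreasing sequence $(N_j)$ and large $t$,
\begin{equation}\label{low}
\|u(t)\|_{H^s}\ge cN_j^s\quad\text{with}\quad j=\Big\lfloor\frac{\sqrt3Mt}{2(T+1)}\Big\rfloor.
\end{equation}

$\bullet$ For Theorem~\ref{main}, choose $\lambda$ and $T$ such that $\frac{\sqrt3}2\frac{\lambda T}{T+1}\ge\kappa$, and take $N_j=2j+1+2\lfloor e^{\lambda jT/s}\rfloor$. The result follows from \eqref{low}.

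$\bullet$ For Theorem~\ref{smooth}, let $G$ be a concave nondecreasing function such that $G\ge1+\log g$, $G(t)\to+\infty$ and $G(t)=o(t)$. Take $N_j=2j+1+2\lfloor e^{\sqrt{jG(j)}}\rfloor$. Then $\log N_j=o(j)$, so $(iii)$ applies to all $s$. By concavity $G(Cj)\le CG(j)=o(\log N_j)$ for all $C\ge1$, and we conclude with \eqref{low}.

$\bullet$ For Corollary~\ref{infl}, take $N_j=2j+1+2\lfloor e^{\sqrt j}\rfloor$. The solution is smooth, and $\nu(a(t))\le Ce^{-c\sqrt t}$. Fix $\eps=\eps_0$ and let $d\to\infty$, so that $M=cd^3$. By $(i)$, we have $\|u(0)\|_{H^s}\ge cd^{3/2+s}\to+\infty$. At the time $t_d=2d/(\sqrt3M)$, which tends to $0$, interpolation gives
$$\|u(t_d)\|_{H^s}\le C\sqrt M\,\nu(a(d))^{\min(|s|,1)}\longrightarrow0.$$
The functions $e^{2iMt}\,\ov u(t_d-t,-x)$ solve the renormalized equation and have the required properties. \qed

\subsection{Proof of Theorem~\ref{itin}}

Fix $\gamma$ with $\max(\lambda,3/4)<\gamma<1$. We first construct finite chains for a truncated system, with $L\ge3$ transitions. The constants $C$ below depend only on $\lambda$ and $\gamma$, and $o(1)$ refers to $T\to\infty$, uniformly in all the other parameters. We take $T$ large, and then $\eps\le e^{-T}$ small depending on $T$ and on $\sum1/N_j$.

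\medskip
\underline{Step 1: Truncation and normal form.}
We restrict all the indices in \eqref{sys} to $|n|\le\max(N_0,\dots,N_L)$. The modes are grouped in pairs $\mathbf a_k=(a_k^+,a_k^-)$, with frequencies $\pm N'_k$. Here $N'_k=N_k$ for $0\le k\le L$, and the indices $k>L$ label the other pairs. For a pair we set
$$m=|a^+|^2+|a^-|^2,\qquad D=|a^+|^2-|a^-|^2,\qquad\zeta=2a^+a^-.$$
When $a^\pm\neq0$, we use the polar coordinates $a^\pm=\sqrt{(m\pm D)/2}\,e^{i(\phi\pm\theta)}$.

Assume that $\sum m_k=1$, and let $\mu_k=\sum_{l\ne k}m_l$ and $\Delta_k=\sum_{l\ne k}\zeta_l$. By inclusion--exclusion, the terms with $\Phi=0$ in the sum of \eqref{sys} add up to $(2-|a_k^\pm|^2)a_k^\pm+\Delta_k\ov{a_k^\mp}$. The resonant system is thus
\begin{equation}\label{res}
i\sqrt3\,\dot a_k^\pm=(\mu_k\mp D_k)a_k^\pm+2\Delta_k\ov{a_k^\mp},
\end{equation}
and its Hamiltonian is
$$\HH=\frac1{\sqrt3}\Big(\sum_{k<l}\big(m_km_l+2\Re\zeta_k\ov{\zeta_l}\big)-\frac12\sum_kD_k^2\Big).$$
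Lemma~\ref{nf} provides a change of unknown $a=\Psi_t(b)$ which turns the truncated system into the Hamiltonian system associated with
$$\KK(t,b)=\HH(b)+\RR(t,b).$$
We write $R=X_\RR$, and we denote by $R_k$ its component on the pair $k$.

\medskip
\underline{Step 2: Coordinates near a pair.}
Let $\rho=e^{-i\pi/3}$. For $v=(x,y)\in\C^2$, define the pair
$$\iota(v)=\frac1{\sqrt2}\big(x\rho+y\ov\rho,\ \ov x\rho+\ov y\,\ov\rho\big).$$
We write $m(v),D(v),\zeta(v),\phi(v),\theta(v)$ for the quantities associated with $\iota(v)$. We have
\begin{equation}\label{quad}
\zeta(v)=|x|^2\rho^2+|y|^2\ov\rho^2+2\Re(x\ov y),\qquad m(v)+2\Re\zeta(v)=3\Re(x\ov y),
\end{equation}
and $m(x,0)=m(0,x)=|x|^2$. The map $v\mapsto e^{i\alpha}v$ adds $\alpha$ to $\theta$. Multiplication of $\iota(v)$ by $e^{i\varphi}$ acts on $v$ by a real matrix $J(\varphi)$.

For $\mu\in\R$ and $\zeta\in\C$, let $A(\mu,\zeta)$ be the real matrix of $z\mapsto-i(\mu z+2\zeta\ov z)/\sqrt3$ in the basis $(\rho,\ov\rho)$ of $\C$. A direct computation gives
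$$
\begin{gathered}
\Lambda:=A(1,1)=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J:=J(\pi/3)=\begin{pmatrix}1&-1\\1&0\end{pmatrix},\\
A_+:=A(1,\rho^2)=\begin{pmatrix}-1&0\\-2&1\end{pmatrix},\qquad A_-:=A(1,\ov\rho^2)=\begin{pmatrix}-1&2\\0&1\end{pmatrix}.
\end{gathered}
$$

In the region $m_j\ge1/3$, $|D_j|\le1/10$ of the unit sphere, we use the following \emph{chart $j$}. The pair $j$ has polar coordinates $(m_j,D_j,\phi_j,\vartheta_j)$, and
$$\mathbf b_k=e^{i\phi_j}\iota(e^{i\alpha_k}v_k)\quad(k\ne j),\qquad m_j=1-\sum_{k\ne j}m(v_k).$$
The $\alpha_k$ are constant angles, chosen in Step 3. By \eqref{res}, the equations for $v_k=(x_k,y_k)$ read
\begin{equation}\label{chart}
\dot v_k=\mathcal A_kv_k+r_k,\qquad \mathcal A_k=A\big(\mu_k+\sqrt3\,\dot\phi_j,\,e^{-2i\phi_j}\Delta_k\big)+\frac i{\sqrt3}D(v_k),
\end{equation}
where $|r_k|\le C|R_k|$ and $e^{-2i\phi_j}\Delta_k=(m_j^2-D_j^2)^{1/2}+\sum_{l\ne j,k}\zeta(v_l)$. Using \eqref{quad}, we also get
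\begin{equation}\label{chart2}
\begin{gathered}
\dot\phi_j=-\sqrt3\sum_{k\ne j}\Re(x_k\ov{y_k})+O(D_j^2)+O(\|R\|),\\
\dot D_j=O(\|R\|),\qquad\dot\vartheta_j=O(D_j)+O(\|R\|).
\end{gathered}
\end{equation}
By phase invariance, $\phi_j$ does not appear in the equations for $(v,D_j,\vartheta_j)$. When $R=0$, the angles $\vartheta_j$ and $\alpha_k$ do not appear either, and the equations for $v$ are even in $D_j$. On bounded sets of $\ell^1$, the resonant vector field and its first two derivatives are bounded independently of the dimension.

Let $q(t)=(1+e^{-2t})^{-1}$, so that $\dot q=2q(1-q)$. The resonant system has a heteroclinic orbit from the pair $j-1$ to the pair $j$, on which $D=0$ and all the other pairs vanish. It is given by
\begin{equation}\label{slider}
\begin{aligned}
v_j&=\big(\sqrt{q(t)},0\big)&&\text{for }t\le0,\text{ in chart }j-1,\\
v_{j-1}&=\big(0,\sqrt{q(-t)}\big)&&\text{for }t\ge0,\text{ in chart }j.
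\end{aligned}
\end{equation}
Near the two values at $t=0$, we take the branches of $(\phi,\theta)$ which are close to $(-\pi/3,0)$ and $(\pi/3,0)$ respectively.

Along \eqref{slider}, the linearized equation for any other pair is $\dot w=B(t)w$, with $w(0^+)=Jw(0^-)$ and
$$B(t)=\begin{cases}(1-q(t))\Lambda+q(t)A_+,&t<0,\\(1-q(-t))\Lambda+q(-t)A_-,&t>0.\end{cases}$$
Let $\varkappa(t)=1/(2\cosh t)$. One checks that
$$U(t)=\Big(\varkappa,-\frac{q(t)^2}{2\varkappa}\Big)\ \text{ for }t<0,\qquad U(t)=\Big(\frac{1-q(-t)^2}{2\varkappa},\varkappa\Big)\ \text{ for }t>0$$
is a solution, with $U(0^+)=(3/4,1/2)$. A second solution $V(t)$ is obtained by exchanging the two components of $U(-t)$. The matrix $P(t)$ with columns $e^{-t}U(t)$ and $e^tV(t)$ has determinant $1/2$, and
\begin{equation}\label{P}
\begin{gathered}
\dot P=BP-P\Lambda,\qquad P(0^+)=JP(0^-),\\
P(-\infty)=\diag(1,\tfrac12),\qquad P(+\infty)=\diag(\tfrac12,1).
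\end{gathered}
\end{equation}

\medskip
\underline{Step 3: Broken orbits.}
Consider parameters
$$\mathbf p=(T_1,\dots,T_{L-1},\theta_1,\dots,\theta_L)\in[T,T+1]^{L-1}\times\T^L,$$
and put $\theta_k=0$ for $k=0$ and for $k>L$. Define
$$t_1=0,\qquad t_{j+1}=t_j+T_j,\qquad t_0=-T/2,\qquad t_{L+1}=t_L+T/2,$$
and $I_j=[t_j,t_{j+1}]$ for $0\le j\le L$. Let $\tau_j$ be the midpoint of $I_j$ for $1\le j\le L-1$, and let $\tau_0=t_0$, $\tau_L=t_{L+1}$.

On $I_j$ we use the chart $j$, with $\alpha_k=\theta_k$ for $k>j$ and $\alpha_k=\vartheta_k(t_{k+1})$ for $k<j$. We look for a solution $X=(v,D,\vartheta)$ of the equations on each $I_j$, with the end conditions
\begin{equation}\label{ends}
y_k(t_0)=0\ \ (k\ne0),\qquad x_k(t_{L+1})=0\ \ (k\ne L),\qquad D_L(t_{L+1})=0,
\end{equation}
and $\vartheta_j(t_j)=\theta_j$ for $0\le j\le L$. At each $t_j$, $1\le j\le L$, we impose
\begin{equation}\label{match}
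\begin{aligned}
&m\big(v_j(t_j^-)\big)=\tfrac12,&&\theta\big(v_j(t_j^-)\big)=0,\\
&m\big(v_{j-1}(t_j^+)\big)=\tfrac12-\textstyle\sum_{k\ne j-1,j}m\big(v_k(t_j^-)\big),&&\theta\big(v_{j-1}(t_j^+)\big)=0,\\
&v_k(t_j^+)=J(\varphi_j)v_k(t_j^-)\quad(k\ne j-1,j),&&D_{j-1}(t_j)=D\big(v_{j-1}(t_j^+)\big),
\end{aligned}
\end{equation}
where $\varphi_j=\phi(v_{j-1}(t_j^+))$. The phases $\phi_j$ are then obtained by integration, from $\phi_0(t_0)=0$ and $\phi_j(t_j)=\phi_{j-1}(t_j)-\varphi_j$.

The resulting function $b$ solves the $\KK$-system on each $I_j$. Conditions \eqref{match} say that at time $t_j$ all the pairs other than $j$ are continuous, and that the pair $j$ has $m=1/2$ and $\theta=\theta_j$ on both sides. Only its coordinates $D$ and $\phi$ may jump. We denote these jumps by $[D]_j$ and $[\phi]_j=-\varphi_j-\phi(v_j(t_j^-))$.

Define an approximate solution $X^0$ on $I_j$ by $D_j=0$, $\vartheta_j=\theta_j$ and
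$$v_{j+1}=\big(\sqrt{q(t-t_{j+1})},0\big)\ \ (\text{if }j<L),\qquad v_{j-1}=\big(0,\sqrt{q(t_j-t)}\big)\ \ (\text{if }j>0),$$
the other components being zero. We measure unknowns and right-hand sides in the norm $L^\infty_t\ell^1_k$, and boundary data in the norm $\ell^\infty_j\ell^1_k$.

Write the whole problem as $\mathcal F_0(X)+\mathcal F_1(X)=0$, where $\mathcal F_1$ collects the terms which come from $R$. By Lemma~\ref{nf}, $\mathcal F_1$ and $d\mathcal F_1$ are $O(\eps)$ near $X^0$. The product of the two nonzero components of $X^0$ is at most $e^{-T}$, and each of them is at most $e^{-T}$ at the far end of $I_j$. Hence $\|\mathcal F_0(X^0)\|\le Ce^{-T}$.

Let $\mathcal L$ be obtained by linearizing $\mathcal F_0$, on each window $[\tau_{j-1},\tau_j]$, at the single orbit \eqref{slider} centred at $t_j$. The part of $X^0$ which is dropped is $O(e^{-T/2})$, so that
$$\|d\mathcal F_0(X)-\mathcal L\|\le C\big(e^{-T/2}+\|X-X^0\|\big).$$
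The coefficients $\mathcal A_k$ are functions of $D_j^2$ and of the quadratic quantities $m(v_l)$, $D(v_l)$, $\zeta(v_l)$, and only one $v_l$ is nonzero on \eqref{slider}. Therefore $\mathcal L$ acts separately on each component $v_k$, and these scalar problems are solved in Lemma~\ref{lin}. Summing over $k$, we find the component $v$ with a bound $C$. We then find $D_j$ by integrating backward from $t_{j+1}$, and $\vartheta_j$ by integrating forward from $t_j$. Each integration costs a factor $CT$, hence $\|\mathcal L^{-1}\|\le CT^2$.

By the contraction principle, the problem has a unique solution $X$ in the ball $\|X-X^0\|\le T^{-3}$. If $X^*$ denotes the solution for $R=0$, we have
\begin{equation}\label{close}
\|X-X^0\|+\|X^*-X^0\|\le C\delta,\quad\delta:=T^2e^{-T},\qquad\|X-X^*\|\le CT^2\eps.
\end{equation}
The solution $X$ is a nondegenerate zero of a finite dimensional shooting problem. By the implicit function theorem and uniqueness, it depends smoothly on $\mathbf p$.

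\medskip
\underline{Step 4: Localization.}
We claim that for all $k$ and all $t\in[t_0,t_{L+1}]$
\begin{equation}\label{local}
|\mathbf b_k(t)|\le C\,\mathbf 1_{k\le L}\,e^{-\gamma\dist(t,I_k)}+C\int_{t_0}^{t_{L+1}}e^{-\gamma|t-t'|}|R_k(t')|\,dt',
\end{equation}
where $R_k(t')=R_k(t',b(t'))$. Indeed, on a window $[\tau_{j-1},\tau_j]$ with $k\ne j-1,j$, estimate \eqref{close} shows that $\mathcal A_k$ and $J(\varphi_j)$ differ from $B(t-t_j)$ and $J$ by $O(\delta)$.

For $k>L$, we apply Lemma~\ref{lin} to \eqref{chart} on $[\tau_0,\tau_L]$. For $k\le L$, the bound $|\mathbf b_k(t)|\le Ce^{-\dist(t,I_k)}$ holds on the one or two windows which meet $I_k$, by \eqref{close}. We then apply Lemma~\ref{lin} on $[\tau_0,\tau_{k-1}]$ and on $[\tau_{k+1},\tau_L]$, when these intervals are present. This proves \eqref{local}.

Set $\nu(t)=\nu(b(t))$ and $\nu_0(t)=\sum_{k\le L}e^{-\dist(t,I_k)/2}N_k^{-1}$. Since $\|R\|\le C\eps\nu$, estimate \eqref{local} gives
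$$\nu\le C\nu_0+C\eps\,e^{-\gamma|\cdot|}*\nu.$$
As $\nu_0(t')\le e^{|t-t'|/2}\nu_0(t)$ and $\gamma>1/2$, the last term can be absorbed in $\sup(\nu/\nu_0)$. We obtain
\begin{equation}\label{nu}
\nu\le C\nu_0,\qquad\int_{t_0}^{t_{L+1}}\nu_0\,dt+\sum_{j=0}^{L+1}\nu_0(t_j)\le CT\sum_{j\ge0}\frac1{N_j}.
\end{equation}

\medskip
\underline{Step 5: The energy of a broken orbit.}
In this step we take $R=0$. The problem is then invariant under $(v,D,\vartheta-\theta)\mapsto(\ov v,-D,\theta-\vartheta)$. By uniqueness, $v$ is real and $D=0$. Let $h_j$ be the value of $\HH$ on $I_j$. We prove that
\begin{equation}\label{energy}
h_j=4\sqrt3\,e^{-2T_j}\big(1+o(1)\big),\qquad1\le j\le L-1.
\end{equation}

$\bullet$ Let $v_{j+1}=(x,y)$ and $\sigma=t-t_j$. On $[\tau_{j-1},\tau_j]$, write $v_{j+1}=P(\sigma)(\xi,\eta)$. On this window $|v_{j+1}|\le Ce^{-T/2}$. By \eqref{P},
$$\dot\xi=\xi+O(\delta e^{-T/2}),\qquad\dot\eta=-\eta+O(\delta e^{-T/2}),$$
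and the jumps at $t_j$ are of the same size as these errors. By \eqref{close}, we have $\eta(\tau_{j-1})=O(\delta)$ and $x(\tau_j)=e^{-T_j/2}(1+o(1))$, whence $\xi(\tau_j)=2e^{-T_j/2}(1+o(1))$. It follows that $\xi(t_j^+)=2e^{-T_j}(1+o(1))$ and $\eta(t_j^+)=o(e^{-T})$. As $U(0^+)=(3/4,1/2)$, we get
$$y(t_j^+)=e^{-T_j}\big(1+o(1)\big).$$

$\bullet$ On $[t_j,\tau_j]$ we need a better bound for the lower left entry of $\mathcal A_{j+1}$. The pair $j$ contributes $m_j\Lambda$, and the pair $j-1$ contributes $q(-\sigma)A_-+O(\delta e^{-\sigma})$. The other pairs contribute $O(\delta^2)$, and $\dot\phi_j=O(\delta e^{-\sigma})$ by \eqref{chart2}. Since $\Lambda$ and $A_-$ are upper triangular, this entry is $O(\delta e^{-\sigma})$. Moreover $|x|\le e^{\sigma-T}+C\delta$, so that
$$\dot y=\big(2q(-\sigma)-1+O(\delta)\big)y+O(\delta^2).$$
We have $\dot\varkappa/\varkappa=2q(-\sigma)-1$ and $\varkappa(0)=1/2$. Hence
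$$y(\tau_j)=2\varkappa(T_j/2)\,y(t_j^+)\big(1+o(1)\big)+O(T\delta^2)=2e^{-3T_j/2}\big(1+o(1)\big).$$
Thus $x_{j+1}y_{j+1}=2e^{-2T_j}(1+o(1))$ at time $\tau_j$.

$\bullet$ The same argument, backward in time from $\tau_{j+1}$ and with $V$ in place of $U$, gives $x_{j-1}y_{j-1}=2e^{-2T_j}(1+o(1))$ at time $\tau_j$.

$\bullet$ By \eqref{quad},
$$\sqrt3\,h_j=3m_j\sum_{k\ne j}x_ky_k+\sum_{k<l,\ k,l\ne j}\big(m_km_l+2\Re\zeta_k\ov{\zeta_l}\big).$$
We evaluate this at time $\tau_j$, where $m_j=1+o(1)$. By \eqref{local}, the terms which involve an index outside $\{j-1,j,j+1\}$ add up to $O(e^{-3\gamma T})=o(e^{-2T})$. The term $(k,l)=(j-1,j+1)$ equals $m_{j-1}m_{j+1}(1+2\cos\psi)$, with $\psi=4\pi/3+o(1)$ and $m_{j\pm1}=O(e^{-T})$. It is also $o(e^{-2T})$, and \eqref{energy} follows.

\medskip
\underline{Step 6: Removing the jumps.}
We return to the full problem. Let $h=4\sqrt3\,e^{-2T-1}$, and define a smooth function on $[T,T+1]^{L-1}\times\T^L$ by
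$$S(\mathbf p)=\sum_{j=0}^L\int_{I_j}\big(\Im(\ov b\cdot\dot b)+\KK(t,b)\big)dt+\frac12\sum_{j=1}^L[\phi]_j-\phi_L(t_{L+1})-h\,t_{L+1}.$$
Let $\Theta=\Im(\ov b\cdot db)$. Since $b$ is a solution on $I_j$, the differential of the integral over $I_j$ is the difference of the values of $\Theta+\KK\,dt$ at the two endpoints.

The contribution of a pair to $\Theta$ is $m\,d\phi+D\,d\theta$. In the chart $j$, it reduces to $m_k\,d\phi_j$ when $k\neq j$ and $x_k=0$ or $y_k=0$. By \eqref{ends}, we thus have $\Theta=0$ at $t_0$ and $\Theta=d\phi_L$ at $t_{L+1}$. At $t_j$, the jump of $\Theta$ is $\frac12d[\phi]_j+[D]_j\,d\theta_j$. Denoting by $[\KK]_j$ the jump of $\KK$ at $t_j$, we get
\begin{equation}\label{dS}
dS=-\sum_{j=1}^L[D]_j\,d\theta_j-\sum_{j=2}^L[\KK]_j\,dt_j+\big(\KK|_{t_{L+1}}-h\big)\,dt_{L+1}.
\end{equation}
In particular,
$$\partial_{T_j}S=\KK|_{t_{j+1}^-}+\sum_{i=j+1}^L\big(\KK|_{t_{i+1}^-}-\KK|_{t_i^+}\big)-h.$$
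By Lemma~\ref{nf}, we have $|\KK-\HH|\le C\eps\nu$, and $|\frac d{dt}\HH(b)|\le C\eps\nu$ on each $I_i$. With \eqref{nu} and \eqref{close}, this gives
$$\partial_{T_j}S=h_j-h+O\Big(\eps T^2+\eps T\sum_i N_i^{-1}\Big),$$
uniformly in $L$. By \eqref{energy}, if $\eps$ is small enough, then $\partial_{T_j}S>0$ when $T_j=T$, and $\partial_{T_j}S<0$ when $T_j=T+1$.

A maximum point of $S$ is therefore an interior critical point. We fix such a point. By \eqref{dS}, we have $[D]_j=0$ and $[\KK]_j=0$ for $2\le j\le L-1$. Then $b(t_j^+)$ is obtained from $b(t_j^-)$ by rotating the phase of the pair $j$ by the angle $[\phi]_j=o(1)$. Along this rotation, the derivative of $\KK$ is $\dot q(0)+o(1)=\frac12+o(1)$. As $[\KK]_j=0$, we conclude that $[\phi]_j=0$. Hence $b$ is an exact solution on $(t_1,t_L)$.

\medskip
\underline{Step 7: Regularity and conclusion.}
Let $s>0$ be such that $N_j^s=O(e^{\lambda jT})$. For $\varrho\ge0$ set
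$$W_t(n)=\big(1+\varrho|n|e^{-\lambda t/s}\big)^s,\qquad Y(\varrho)=\sup_{t_0\le t\le t_{L+1}}\|b(t)\|_{W_t}.$$
The weights $W_t$ are submultiplicative, and $W_t\le e^{\lambda|t-t'|}W_{t'}$. We have $t\ge(k-1)T$ on $I_k$. So there exists $\varrho_s>0$, independent of $L$ and $\eps$, such that $W_t(N_k)\le2$ for all $k\le L$, $t\in I_k$ and $\varrho\le\varrho_s$.

We multiply \eqref{local} by $W_t(N_k')$ and sum over $k$. Since $\gamma>\lambda$, we get
$$Y(\varrho)\le C_1+C\sup_t\|R(t,b(t))\|_{W_t},\qquad0\le\varrho\le\varrho_s,$$
where $C_1$ and $C$ do not depend on $s$. We may assume that $Y(0)\le C_1$. By Lemma~\ref{nf}, the bound $Y(\varrho)\le C_1+1$ implies $Y(\varrho)\le C_1+C\eps$. The function $Y$ is continuous, because the dimension is finite. Hence $Y(\varrho_s)\le C_1+1$, under a smallness condition on $\eps$ which does not depend on $s$.

Let $a=\Psi_t(b)$, which solves the truncation of \eqref{sys} on $[0,t_L]$. By Lemma~\ref{nf},
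\begin{equation}\label{tight}
\sum|n|^s|a_n(t)|\le C_se^{\lambda t},\qquad0\le t\le t_L.
\end{equation}
Furthermore $\|a-b\|\le C\eps\nu(b)$. Thus \eqref{close} gives $(i)$ for $j\le L-1$, and \eqref{nu} gives $(ii)$.

It remains to let $L\to\infty$. Since $\log N_j=O(j)$, estimate \eqref{tight} holds for some $s>0$. Moreover $a$ and $\dot a$ are bounded in $\ell^1$. By Ascoli's theorem and a diagonal argument, along a subsequence the times $t_j$ converge and the solutions converge in $\ell^1$, locally uniformly in time. The limit solves \eqref{sys}, has mass one, and satisfies $(i)$, $(ii)$ and $(iii)$. \qed

\appendix

\section{Some technical results}

\subsection{The normal form}

We work with the truncated system of Step 1. A weight is an even function $W\ge1$ on $\Z$ such that $W(n+n')\le W(n)W(n')$.

\begin{lem}\label{nf}
There exist symplectic diffeomorphisms $\Psi_t$ which preserve the mass, and a smooth function $\RR(t,b)$ which is invariant under $b\mapsto e^{i\varphi}b$, with the following properties. On the unit sphere, $a=\Psi_t(b)$ solves the truncation of \eqref{sys} if and only if $\dot b=X_\HH(b)+R(t,b)$, where $R=X_\RR$. For every $r>0$ there exist $C$ and $\eps_1>0$, independent of the truncation and of the weight $W$, such that for $\eps\le\eps_1$
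$$
\begin{aligned}
&\|\Psi_t(b)-b\|+|\RR|+\|R\|\le C\eps\nu(b),\quad\|d_bR\|\le C\eps&&\text{if }\|b\|\le r,\\
&\|\Psi_t(b)-b\|_W+\|R\|_W\le C\eps&&\text{if }\|b\|_W\le r.
\end{aligned}
$$
\end{lem}

\begin{proof}
On the unit sphere the vector field of the system is $X_\HH+X_G$, where $G=\partial_t\chi$ and
$$\chi(t,a)=\frac\eps{\sqrt3}\sum_{\substack{n_1-n_2+n_3=n\\\Phi\ne0}}\frac{e^{i\Phi t/\eps}}{i\Phi}\,a_{n_1}\ov{a_{n_2}}a_{n_3}\ov{a_n}\in\R.$$
For fixed $t$, let $\Psi^\sigma$ be the flow of $X_\chi$, which preserves the mass, and set $\Psi_t=\Psi^1$. We have
$$(d\Psi^1)^{-1}\partial_t\Psi^1=\int_0^1X_{G\circ\Psi^\sigma}\,d\sigma.$$
The new Hamiltonian is therefore $\HH+\RR$, with
$$\RR=\HH\circ\Psi^1-\HH+\int_0^1\big(G\circ\Psi^1-G\circ\Psi^\sigma\big)\,d\sigma.$$

The fields $X_\HH$, $X_G$ and $\eps^{-1}X_\chi$ are cubic convolutions with bounded coefficients. They are bounded, with all their derivatives, on the balls of $\|\cdot\|_W$. Hence $\Psi^\sigma-\mathrm{Id}$ and its first two derivatives are $O(\eps)$ on these balls, for $0\le\sigma\le1$.

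By \eqref{gain}, we also have $\|X_\chi(b)\|+\|dX_\chi(b)\|\le C\eps\nu(b)$ on the balls of $\ell^1$. Since $\nu\le\|\cdot\|$, Gronwall's lemma gives
$$\|\Psi^\sigma(b)-b\|+\|d\Psi^\sigma(b)-\mathrm{Id}\|\le C\eps\nu(b).$$
All the estimates now follow from the formula $X_{F\circ\Psi^\sigma}=(d\Psi^\sigma)^{-1}X_F\circ\Psi^\sigma$, applied with $F=\HH$ and $F=G$.
\end{proof}

\subsection{The linear problem}

We use the notations of Step 3. Let $B_k(t)$ be the coefficient of $\mathcal L$ on the component $k$. It is a real-linear map of $\C^2$, defined for $t\notin I_k$ (for all $t$ if $k>L$). On a window $[\tau_{j-1},\tau_j]$ with $k\ne j-1,j$, we have $B_k(t)=B(t-t_j)$.

Let $[t',t'']$ be a nontrivial interval on whose interior $B_k$ is defined. Assume that $t'$ is one of the $\tau_j$ or $t_{k+1}$, and that $t''$ is one of the $\tau_j$ or $t_k$. We consider
\begin{equation}\label{linpb}
\dot w=B_kw+f,\qquad w(t_j^+)=Jw(t_j^-)+g_j\quad\text{for }t'<t_j<t'',
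\end{equation}
with boundary data $g'$ at $t'$ and $g''$ at $t''$. At an endpoint $\tau_j$, we prescribe the second component of $w$ if it is the left endpoint, and the first one if it is the right endpoint. At an endpoint $t_k$ or $t_{k+1}$, we prescribe $(dm\cdot w,\,d\theta\cdot w)$, the differentials being taken at the corresponding point of \eqref{slider}.

\begin{lem}\label{lin}
Let $0<\gamma<1$. There exist $C$ and $\delta_0>0$ such that, for $T$ large enough, this problem has a unique solution, and
$$|w(t)|\le C\Big(\int_{t'}^{t''}e^{-\gamma|t-\sigma|}|f(\sigma)|\,d\sigma+\sum_je^{-\gamma|t-t_j|}|g_j|+e^{-\gamma(t-t')}|g'|+e^{-\gamma(t''-t)}|g''|\Big).$$
The same holds if $B_k(t)$ and the matrices $J$ in \eqref{linpb} are perturbed by at most $\delta_0$.
\end{lem}

\begin{proof}
We conjugate the problem to one with constant coefficients.

$\bullet$ Consider first an endpoint $t_k$, and set $\sigma=t-t_k\le0$. Near $t_k$, the equation is the linearization at $(\sqrt{q(\sigma)},0)$ of an autonomous system on $\C^2$ which commutes with $v\mapsto e^{i\alpha}v$. Its coefficient is $\Lambda+O(e^{2\sigma})$. We use Levinson's theorem \cite[Theorem 1.3.1]{Ea}: an integrable perturbation of a constant diagonal system $\dot w=\Lambda w$ has a fundamental matrix $\widetilde P(\sigma)e^{\sigma\Lambda}$ with $\widetilde P\to\mathrm{Id}$ as $\sigma\to-\infty$.

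The solutions which decay at $-\infty$ form a real plane. By the two symmetries, this plane is spanned by $(\partial_\sigma\sqrt q,0)$ and $(i\sqrt q,0)$. At $\sigma=0$, the map $(dm,d\theta)$ sends these vectors to $(1/2,0)$ and $(0,1)$. Therefore, if $w=\widetilde P(\xi,\eta)$, the boundary condition at $t_k$ can be solved for $\xi$. In the same way, at an endpoint $t_{k+1}$ the boundary condition can be solved for $\eta$.

$\bullet$ For $|t-t_j|\le T/4$, define $P_k(t)$ to be $P(t-t_j)$ if $k\ne j-1,j$, and to be the matrix just constructed otherwise. We interpolate linearly between these intervals, and we extend by constants on $[\tau_0,t_1-T/4]$ and $[t_L+T/4,\tau_L]$. On the added pieces, $B_k=\Lambda+o(1)$ and $\dot P_k=O(1/T)$, and $P_k$ is within $o(1)$ of a diagonal matrix with entries in $[1/2,1]$.

By \eqref{P}, the substitution $w=P_k(\xi,\eta)$ changes $B_k$ into $\Lambda+o(1)$ and $J$ into the identity. The boundary conditions become
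$$\eta(t')+C'\xi(t')=\widetilde g',\qquad\xi(t'')+C''\eta(t'')=\widetilde g'',$$
where $C'$ and $C''$ are bounded, $|\widetilde g'|\le C|g'|$ and $|\widetilde g''|\le C|g''|$.

$\bullet$ When the coefficient is exactly $\Lambda$, we integrate $\xi$ backward and $\eta$ forward. We then add multiples of $e^{t-t''}$ and $e^{t'-t}$ to satisfy the boundary conditions. The linear system for these two constants is $\mathrm{Id}+O(e^{-T/2})$, since $t''-t'\ge T/2$. This gives existence, uniqueness and the estimate with $\gamma=1$.

The term $o(1)$ and the perturbations of size $\delta_0$ are then treated by a Neumann series, thanks to the bound
$$\int_\R e^{-|t-\sigma|}e^{-\gamma|\sigma-\sigma'|}\,d\sigma+\sum_je^{-|t-t_j|}e^{-\gamma|t_j-\sigma'|}\le C_\gamma\,e^{-\gamma|t-\sigma'|}.\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} G. P. Agrawal, \emph{Nonlinear Fiber Optics}, 5th edition, Academic Press, 2013.

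\bibitem{BB} M. Berti and P. Bolle, A functional analysis approach to Arnold diffusion, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 19 (2002), 395--450.

\bibitem{Bessi} U. Bessi, An approach to Arnold's diffusion through the calculus of variations, \emph{Nonlinear Anal.} 26 (1996), 1115--1135.

\bibitem{B93} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. II, \emph{Geom. Funct. Anal.} 3 (1993), 209--262.

\bibitem{B96} J. Bourgain, On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE, \emph{Int. Math. Res. Not.} (1996), 277--304.

\bibitem{B00} J. Bourgain, Problems in Hamiltonian PDE's, \emph{Geom. Funct. Anal.}, Special Volume (2000), 32--56.

\bibitem{Chen1} X. Chen, Infinite cascades for the defocusing cubic half-wave equation on the torus, arXiv:2609.24930.

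\bibitem{Chen2} X. Chen, Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus, arXiv:2611.24906.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, \emph{Invent. Math.} 181 (2010), 39--113.

\bibitem{DT} A. Debussche and Y. Tsutsumi, Quasi-invariance of Gaussian measures transported by the cubic NLS with third-order dispersion on $\mathbf T$, arXiv:2002.04899.

\bibitem{Ea} M. S. P. Eastham, \emph{The Asymptotic Solution of Linear Differential Systems}, Oxford University Press, 1989.

\bibitem{GG} P. G\'erard and S. Grellier, The cubic Szeg\H{o} equation and Hankel operators, \emph{Ast\'erisque} 389 (2017).

\bibitem{Giu} F. Giuliani, Transfers of energy through fast diffusion channels in some resonant PDEs on the circle, arXiv:2009.04228.

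\bibitem{GPT} B. Gr\'ebert, \'E. Paturel and L. Thomann, Beating effects in cubic Schr\"odinger systems and growth of Sobolev norms, \emph{Nonlinearity} 26 (2013), 1361--1376.

\bibitem{GK} M. Guardia and V. Kaloshin, Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation, \emph{J. Eur. Math. Soc.} 17 (2015), 71--149.

\bibitem{Hani} Z. Hani, Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations, \emph{Arch. Ration. Mech. Anal.} 211 (2014), 929--964.

\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia, Modified scattering for the cubic Schr\"odinger equation on product spaces and applications, \emph{Forum Math. Pi} 3 (2015), e4.

\bibitem{Lin} X.-B. Lin, Using Melnikov's method to solve Silnikov's problems, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 116 (1990), 295--325.

\bibitem{MM} A. Maspero and F. Murgante, One dimensional energy cascades in a fractional quasilinear NLS, \emph{Arch. Ration. Mech. Anal.}

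\bibitem{MT1} T. Miyaji and Y. Tsutsumi, Existence of global solutions and global attractor for the third order Lugiato--Lefever equation on $\mathbf T$, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017), 1707--1725.

\bibitem{MT2} T. Miyaji and Y. Tsutsumi, Local well-posedness of the NLS equation with third order dispersion in negative Sobolev spaces, \emph{Differential Integral Equations} 31 (2018), 111--132.

\bibitem{OTT} T. Oh, Y. Tsutsumi and N. Tzvetkov, Quasi-invariant Gaussian measures for the cubic nonlinear Schr\"odinger equation with third order dispersion, \emph{C. R. Math. Acad. Sci. Paris} 357 (2019), 366--381.

\bibitem{PTV} F. Planchon, N. Tzvetkov and N. Visciglia, On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds, \emph{Anal. PDE} 10 (2017), 1123--1147.

\bibitem{Soh} V. Sohinger, Bounds on the growth of high Sobolev norms of solutions to nonlinear Schr\"odinger equations on $S^1$, \emph{Differential Integral Equations} 24 (2011), 653--718.

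\bibitem{Thi} J. Thirouin, Optimal bounds for the growth of Sobolev norms of solutions of a quadratic Szeg\H{o} equation, \emph{Trans. Amer. Math. Soc.} 371 (2019), 3673--3690.

\bibitem{TS} D. V. Turaev and L. P. Shilnikov, On Hamiltonian systems with homoclinic curves of a saddle, \emph{Soviet Math. Dokl.} 39 (1989), 165--168.

\bibitem{Xu} H. Xu, Large-time blowup for a perturbation of the cubic Szeg\H{o} equation, \emph{Anal. PDE} 7 (2014), 717--731.

\end{thebibliography}

\end{document}
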